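\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{notation*}{Notation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{proviso}[thm]{Proviso}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
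\newcommand{\m}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title{Integer values of o-minimal germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a germ at $+\infty$ which is definable in $\R_{\an,\exp}$ and takes integer values at all large integers. Wilkie conjectured that $f$ is an exponential polynomial as soon as its growth rate $\lim|f(x)|^{1/x}$ is finite. We prove the conjecture for all rates smaller than $4$ and disprove it for every rate from $4$ on. In particular, the finite rates of nonzero integer-valued germs are exactly the numbers $4\cos^2(\pi/m)$, for integers $m\geq3$, and the real numbers $\geq4$. We also show that, at any finite rate, the conjectured conclusion holds precisely when the support of the transasymptotic expansion of $f$ satisfies a finiteness condition. The same results hold for $\R_{\an^*,\exp}$.
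\end{abstract}

\maketitle

\section{Introduction}

Given a germ $f$ at $+\infty$, definable in the expansion $\R_{\an,\exp}$ of the real field by restricted analytic functions and the exponential function, we measure its growth by the \emph{rate}
\[
\rho(f)=\lim_{x\to+\infty}|f(x)|^{1/x}\in[0,+\infty],
\]
which exists by o-minimality. We call $f$ \emph{integer-valued} if $f(n)\in\Z$ for all large integers $n$. The obvious integer-valued germs of finite rate are \emph{exponential polynomials}, that is, finite sums $\sum_iP_i(x)\alpha_i^x$ with nonzero $P_i\in\R[x]$ and distinct \emph{bases} $\alpha_i>0$. Wilkie \cite{Wil16} conjectured that there are no others: an integer-valued definable germ of finite rate should be an exponential polynomial whose bases are algebraic integers.

The Main Theorem (Section \ref{sec:main}) settles this conjecture. It is true if $\rho(f)<4$, and it fails at every rate $\rho\geq4$. In fact, \emph{every} definable germ is within $4^x\exp(O(x/\log x))$ of continuum many integer-valued definable germs. The Main Theorem also locates the cause of the failure. Rolin, Servi and Speissegger \cite{RSS24} attach to each germ definable in a structure $\R_{\cA,\exp}$, for a suitable generalized quasianalytic class $\cA$, a transseries called its transasymptotic expansion, and they use it to obtain necessary conditions for definability. We show that an integer-valued germ of finite rate is an exponential polynomial if and only if this expansion is \emph{sparse} (Definition \ref{def:sparse}). Roughly speaking, sparseness forbids infinite series in a monomial of intermediate size, such as $e^{-\sqrt x}$. Our results hold for several classes $\cA$, including the class $\an^*$ of convergent generalized power series.

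The problem goes back to P\'olya's theorem \cite{Pol15} that an entire function of exponential type less than $\log2$, with integer values on $\mathbb N$, is a polynomial. This was refined by Selberg \cite{Sel41} and Pisot \cite{Pis42}. Jones, Thomas and Wilkie \cite{JTW12} began the study of the definable analogue. Wilkie \cite{Wil16} proved that an integer-valued germ definable in $\R_{\an,\exp}$, of rate less than $2$, is a polynomial, and Jones and Qiu \cite{JQ21} weakened the arithmetic hypothesis under stronger growth conditions. The best previous result known to us is due to Bhardwaj, McCulloch, Ramachandran and Woo \cite{BMRW24}: if $f=O(2^{(1+10^{-5})x})$, then $f=P_1(x)+P_2(x)2^x$. This left two questions:
\begin{enumerate}
\item Does Wilkie's conjecture hold at all finite rates?
\item If not, where does it stop, and what distinguishes the exceptions?
\end{enumerate}
We answer both. Our counterexamples involve a restricted analytic function constructed for the purpose; we do not know whether there are counterexamples in $\R_{\exp}$.

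\medskip

The negative part of the Main Theorem rests on the Interpolation Theorem \ref{thm:interpolation}, which concerns germs of the form $F(1/v,e^{-v})$, where $F$ is analytic at the origin and $v$ is a fixed germ, such as $x/(\log x)^3$. These germs have convergent expansions, yet at exponential precision they are almost as flexible as arbitrary bounded holomorphic functions of $v$ on a half-plane. The Sampling Lemma \ref{lem:sampling} makes this precise by means of a form of Poisson summation. Applied to Blaschke products, it gives a triangular interpolation system, and integer values are then obtained by the classical device of rounding one coefficient at a time.

\medskip

The positive parts use complex continuation, following the strategy of \cite{Wil16}. For $\R_{\an,\exp}$, the continuation results we need are variants of those of Wilkie and of Kaiser and Speissegger \cite{KS19}; we derive them from \cite{RSS24}. Below the rate $4$ we apply P\'olya's rationality criterion, as Pisot did for entire functions. The constant $4$ appears because a segment of length $\rho$ has capacity $\rho/4$. For sparse germs of arbitrary finite rate, we first construct a linear recurrence with polynomial coefficients, using Siegel's lemma and extrapolation. This scheme is that of Perelli and Zannier \cite{PZ84}. Our extrapolation step is different, and depends on continuation to arbitrarily wide sectors of the Riemann surface of the logarithm.

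\medskip

Section \ref{sec:continuation} recalls transasymptotic expansions and establishes the continuation results. Section \ref{sec:interpolation} contains the Interpolation Theorem. We state and prove the Main Theorem in Section \ref{sec:main}, and draw consequences in Section \ref{sec:applications}.

\section{Analytic continuation of definable germs}\label{sec:continuation}

\begin{notation*}
The variable $x$ ranges over a neighbourhood of $+\infty$ in $\R$. We write $f\prec g$ for $f=o(g)$, and $\log_k$ for the $k$-th iterate of $\log$, with $\log_0x=x$. We consider the sectors
\[
S(\Theta,R)=\{re^{i\theta}:\ r>R,\ |\theta|<\Theta\}
\]
of the Riemann surface of the logarithm. A germ has a property \emph{on every sector} if, for each $\Theta>0$, it extends holomorphically to some $S(\Theta,R)$ and has the property there. Limits are taken as $|z|\to\infty$, uniformly in $\arg z$. If this is only required for $\Theta<\pi/2$, we say \emph{on every acute sector}.
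\end{notation*}

\subsection{Transasymptotic expansions}

We refer to \cite{RS15} and \cite[Section 3]{RSS24} for generalized quasianalytic classes. Such a class $\cA$ provides algebras $\cA_\ell$ of germs at the origin of $[0,+\infty)^\ell$, and each $a\in\cA_\ell$ is determined by a generalized power series $\widehat a$. The class is stable under setting variables equal to zero and under the operators $x_i\,\partial/\partial x_i$.

\begin{proviso}\label{proviso:A}
We fix a generalized quasianalytic class $\cA$, with field of exponents $\mathbb K$, which contains all convergent power series. As in \cite{RSS24}, we assume that $\cA$ is $\an^*$ or is natural and truncation closed. We also assume:
\begin{itemize}
\item[(W)] For $a\in\cA_\ell$ and $\Theta<\pi/2$, the function $a(e^{-s_1},\ldots,e^{-s_\ell})$ extends holomorphically to some $S(\Theta,R)^\ell$, where it tends to $a(0)$ as $\min_i|s_i|\to\infty$.
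\end{itemize}
We let $\cH$ be the Hardy field of germs at $+\infty$ definable in $\R_{\cA,\exp}$.
\end{proviso}

Condition (W) holds, by absolute convergence, for the class $\an$ of convergent power series and for the class $\an^*$ of \cite{DS98}. The reader interested only in Wilkie's conjecture may take $\cA=\an$ and $\mathbb K=\mathbb Q$.

The next statement collects what we use from \cite[Lemma 3.13, Corollary 3.14, Theorem 3.17 and Section 4]{RSS24}. We identify each monomial germ with the corresponding transmonomial.

\begin{thm}[Rolin, Servi, Speissegger]\label{thm:RSS}
There are a multiplicative group $\cM\subseteq\cH$ of positive germs, totally ordered by $\prec$, and a field embedding $\phi$ of $\cH$ into the Hahn field $\R((\cM))$ with the following properties. Write $\Supp(f)$ for the support of $\phi(f)$, and call $f$ \emph{purely infinite} if $\m\succ1$ for all $\m\in\Supp(f)$.
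\begin{enumerate}
\item Let $G$ be a subgroup of $\cM$ stable under $\mathbb K$-powers. The germs
\[
\m_0\,a(\m_1,\ldots,\m_\ell),\qquad a\in\cA_\ell,\quad \m_0,\ldots,\m_\ell\in G,\quad \m_1,\ldots,\m_\ell\prec1,
\]
form a field $\cF(G)$, and $\phi$ maps such a germ to $\m_0\,\widehat a(\m_1,\ldots,\m_\ell)$. Each nonzero element of $\cF(G)$ has a representation of this kind with $a(0)\neq0$, called a \emph{monomial form}.
\item We have $\cM=\bigcup_{n,k}\cM_{n,k}$ and $\cH=\bigcup_{n,k}\cF(\cM_{n,k})$, where the groups $\cM_{n,k}$ increase with $n$ and are given by $\cM_{0,k}=(\log_kx)^{\mathbb K}$ and
\[
\cM_{n+1,k}=\{\m e^{\psi}:\ \m\in\cM_{0,k},\ \psi\in\cF(\cM_{n,k})\text{ purely infinite}\}.
\]
\end{enumerate}
\end{thm}

The series $\phi(f)$ is the \emph{transasymptotic expansion} of $f$. If $\m_0a(\m_1,\ldots,\m_\ell)$ is a monomial form of $f$, then $f\sim a(0)\m_0$ and $\m_0=\max\Supp(f)$. We need three convex subgroups of $\cM$:
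\begin{align*}
\cP&=\{\m:\ \log\m=O(\log x)\},\\
\cN&=\{\m:\ \log\m=O(x^\varepsilon)\text{ for all }\varepsilon>0\},\\
\cE&=\{\m:\ \log\m=O(x)\}.
\end{align*}

\begin{defn}[Sparse germs]\label{def:sparse}
A germ $f\in\cH$ of finite rate is \emph{sparse} if, for every $\eta>0$, the set $\{\m\in\Supp(f):\rho(\m)\geq\eta\}$ meets only finitely many cosets of $\cN$.
\end{defn}

\begin{example}\label{ex:sparse}
The germs $x^d\alpha^x$ are monomials, so exponential polynomials are sparse. So is $e^{5x+\sqrt x}F(1/x,1/\log x,e^{-x})$, for any convergent power series $F$. The germ $e^{5x}/(1-e^{-\sqrt x})$ is not sparse.
\end{example}

\begin{lem}[Truncation]\label{lem:truncation}
Let $G$ be a convex subgroup of $\cM$, and let $f=\m_0a(\m_1,\ldots,\m_\ell)$ be a monomial form. Let $f_G$ be obtained by replacing by $0$ those arguments of $a$ which are not in $G$. Then $\phi(f_G)$ consists of the terms of $\phi(f)$ with monomial in $\m_0G$, and $\Supp(f-f_G)$ lies below $\m_0G$.
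\end{lem}

\begin{proof}
By convexity, a product $\m_1^{r_1}\cdots\m_\ell^{r_\ell}$ with all $r_i\geq0$ lies in $G$ if $r_i=0$ whenever $\m_i\notin G$, and lies below $G$ otherwise. Now apply Theorem \ref{thm:RSS}(1).
\end{proof}

\subsection{Regular germs}

\begin{defn}[Regularity]
A nonzero germ $h\in\cH$ is \emph{regular of index} $\sigma\in\R$ if, on every sector, it has no zeros and $zh'(z)/h(z)\to\sigma$.
\end{defn}

\begin{rem}\label{rem:regular}
Integration along arcs and along the real axis shows that such a germ satisfies
\begin{equation}\label{eq:regular}
h(re^{i\theta})\sim h(r)e^{i\sigma\theta}\ \text{ on every sector},\qquad \frac{\log|h(x)|}{\log x}\to\sigma .
\end{equation}
Hence a regular germ with a finite limit on the real axis has the same limit on every sector. Conversely, a germ which tends to a nonzero constant on every sector is regular, by Cauchy's estimates. Products and quotients of regular germs are regular, and so are the real powers of the germs $\log_kx$.
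\end{rem}

\begin{prop}\label{prop:regular}
If $\m\in\cE$ and $\m\neq1$, then $\log\m$ is regular.
\end{prop}

\begin{proof}
Fix $k$, and put $\cP_n=\cP\cap\cM_{n,k}$, $K_n=\cF(\cP_n)$ and $\partial h=h'/(\log_kx)'$. We first note that
\begin{equation}\label{eq:pure}
\psi\in\cF(\cM_{n,k})\text{ purely infinite and }\psi=O(x)\ \Longrightarrow\ \psi\in K_n .
\end{equation}
Indeed, $\Supp(\psi)\subseteq\cP$. If $\psi\neq0$, take a monomial form with monomials in $\cM_{n,k}$; Lemma \ref{lem:truncation} gives $\psi=\psi_{\cP}\in K_n$.

We prove by induction on $n$ that every $\m\in\cP_n$ is regular and satisfies $\partial\m/\m\in K_n$. This statement has two consequences. First, $K_n$ is stable under $\partial$, by the chain rule. Second, every nonzero element $\m_0a(\m_1,\ldots,\m_\ell)$ of $K_n$, written in monomial form, is regular. To see this, note that for $i\geq1$ the function $-\log\m_i(z)$ has, on every sector, bounded imaginary part and real part tending to $+\infty$, by \eqref{eq:regular}. So $a(\m_1,\ldots,\m_\ell)\to a(0)$ on every sector, by (W).

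The case $n=0$ is clear. Let $\m=\mathfrak n e^\psi\in\cP_{n+1}$, with $\mathfrak n\in\cM_{0,k}=\cP_0$ and $\psi\in\cF(\cM_{n,k})$ purely infinite and nonzero. Then $\psi=O(\log x)$, so $\psi\in K_n$ by \eqref{eq:pure}. Hence $\partial\psi$ is a nonzero element of $K_n$, and $\partial\m/\m\in K_n\subseteq K_{n+1}$. The germ $x\psi'=x(\log_kx)'\,\partial\psi$ is regular, and its limit at $+\infty$ is finite by l'H\^opital's rule. By Remark \ref{rem:regular}, $z\psi'(z)$ has this limit on every sector. Thus $e^\psi$ is regular, and so is $\m$. This completes the induction.

Finally, let $1\neq\m\in\cE$. By Theorem \ref{thm:RSS}(2), $\log\m$ is purely infinite and lies in $\cF(\cM_{n,k})$ for some $n,k$. By \eqref{eq:pure} it lies in $K_n$, so it is regular.
\end{proof}

\begin{cor}\label{cor:monomials}
\
\begin{enumerate}
\item If $\m\in\cE$, then $\log\m(z)=z\log\rho(\m)+o(|z|)$ on every sector.
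\item Let $a\in\cA_\ell$ and $\m_1,\ldots,\m_\ell\prec1$. Then $a(\m_1,\ldots,\m_\ell)$ is bounded on every acute sector if all $\m_i$ are in $\cE$, and on every sector if all $\m_i$ are in $\cN$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Remark \ref{rem:regular} to $x^{-1}\log\m$. For (2), the germ $s_i=-\log\m_i$ is regular. By \eqref{eq:regular}, its index $\sigma_i$ lies in $[0,1]$, and is $0$ if $\m_i\in\cN$. Since $|s_i(z)|\to\infty$ and $\arg s_i(z)=\sigma_i\arg z+o(1)$, we conclude by (W).
\end{proof}

\subsection{Germs of finite rate}

\begin{prop}[Continuation]\label{prop:continuation}
Let $f\in\cH$ with $0<\rho(f)<\infty$. There is $g\in\cH$ such that $\rho(f-g)=0$ and $|g(z)|\leq\rho(f)^{\re z}e^{o(|z|)}$ on every acute sector.
\end{prop}

\begin{proof}
The leading monomial of $f$ lies in $\cE$ and has rate $\rho(f)$. Take $g=f_{\cE}$, and apply Lemma \ref{lem:truncation} and Corollary \ref{cor:monomials}.
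\end{proof}

\begin{defn}[Zero type]
We let $\cZ$ be the set of germs $g\in\cH$ such that $|g(z)|\leq e^{o(|z|)}$ on every sector. It is a ring, it contains $\R[x]$, and it is stable under the translations $g(x)\mapsto g(x+a)$.
\end{defn}

\begin{lem}\label{lem:zerotype}
Every nonzero $g\in\cZ$ has rate $1$.
\end{lem}

\begin{proof}
Clearly $\rho(g)\leq1$; suppose that $\rho(g)<1$. For large $R$, the function $g(ze^{i\pi/2})g(ze^{-i\pi/2})$ is holomorphic and of exponential type on $\{|z|\geq R,\ |\arg z|\leq\pi/2\}$. It decays exponentially along both boundary rays. The map $z\mapsto z-R^2/z$ takes this region onto the closed right half-plane. By Carlson's theorem \cite[\S5.8]{Tit39}, a function of exponential type on a half-plane which decays exponentially on the boundary line vanishes identically. Hence $g=0$.
\end{proof}

\begin{prop}[Decomposition]\label{prop:decomposition}
Let $f$ be sparse with $\rho(f)>0$. There are a finite or infinite sequence $\rho(f)=\alpha_1>\alpha_2>\cdots>0$ and nonzero germs $g_i\in\cZ$ such that
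\[
r_i:=f-\sum_{j\leq i}\alpha_j^xg_j\qquad\text{satisfies}\qquad\rho(r_i)=\alpha_{i+1}.
\]
Here $\alpha_{i+1}$ means $0$ if $i$ is the last index, and $\alpha_i\to0$ if there is no last index.
\end{prop}

\begin{proof}
By Corollary \ref{cor:monomials}, $f_{\cN}\in\rho(f)^x\cZ$. By Lemma \ref{lem:truncation}, $\Supp(f-f_{\cN})$ is obtained from $\Supp(f)$ by removing its part in the highest coset of $\cN$. Repeat the operation as long as the remainder has positive rate. Since $f$ is sparse, for each $\eta>0$ the remainder has rate less than $\eta$ after finitely many steps. It remains to collect the terms of equal rate.
\end{proof}

\section{Interpolation by definable germs}\label{sec:interpolation}

\begin{notation}
We let $\mathbb D=\{(t,u)\in\CC^2:|t|,|u|<1/2\}$. We let $\mathcal B$ be the space of rational functions which are bounded on $\{\re\zeta\geq0\}$, with the supremum norm $\|\cdot\|$ on this half-plane.
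\end{notation}

\subsection{Sampling}

\begin{lem}[Sampling]\label{lem:sampling}
Let $L\geq1$ and $q\geq30L$ be integers. There is a linear map $g\mapsto F_g$ from $\mathcal B$ to the holomorphic functions on $\mathbb D$ such that $|F_g|\leq L4^L\|g\|$ and, for all real $v$ with $2<v\leq L$,
\[
\left|v^{2L}(1+v/L)^q\,F_g(1/v,e^{-v})-g(v)\right|\leq e^{-q}\|g\|.
\]
\end{lem}

\begin{proof}
Define
\[
K(t,\zeta)=\prod_{0<|l|\leq L}\frac{1-t(\zeta-2\pi il)}{2\pi il},\qquad
F_g(t,u)=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{g(\zeta)K(t,\zeta)}{(1+\zeta/L)^q\,(1-ue^\zeta)}\,d\zeta .
\]
Let $\zeta=iy$ and $(t,u)\in\mathbb D$. Each numerator in $K$ has modulus at most $(1+\pi)L+|y|/2\leq4.2\,L\,|1+\zeta/L|$. The product of the denominators has modulus $(2\pi)^{2L}L!^2\geq(2\pi L/e)^{2L}$. Hence $|K|\leq4^L|1+\zeta/L|^{2L}$. As $|1-ue^\zeta|\geq1/2$, the function $F_g$ is holomorphic on $\mathbb D$, and
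\[
|F_g|\leq\frac{4^L\|g\|}{\pi}\int_{\R}\frac{dy}{1+y^2/L^2}=L4^L\|g\| .
\]

Now let $t=1/v$ and $u=e^{-v}$. The function $1/(1-e^{\zeta-v})$ has simple poles with residue $-1$ at the points $v+2\pi ij$, $j\in\Z$. It is uniformly bounded on the boundaries of the rectangles $\{0\leq\re\zeta\leq T,\ |\im\zeta|\leq T\}$, where $T$ is a large odd multiple of $\pi$. The rest of the integrand is $O(|\zeta|^{-2})$. Closing the contour to the right, we get
\[
F_g(1/v,e^{-v})=\sum_{j\in\Z}\frac{g(v+2\pi ij)\,K(1/v,v+2\pi ij)}{(1+(v+2\pi ij)/L)^q}.
\]
The kernel was chosen so that
\[
K(1/v,v+2\pi ij)=v^{-2L}\prod_{l=1}^L\left(1-\frac{j^2}{l^2}\right).
\]
Multiply the sum by $v^{2L}(1+v/L)^q$. The term $j=0$ becomes $g(v)$, and the terms with $0<|j|\leq L$ vanish. For $|j|>L$ the last product has modulus at most $(e|j|/L)^{2L}$, and $|1+2\pi ij/(L+v)|\geq\pi|j|/L$. So the remaining terms contribute at most
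\[
2\|g\|\sum_{j>L}\left(\frac{ej}L\right)^{2L}\left(\frac{\pi j}L\right)^{-q}\leq2Le^{2L}\pi^{-q}\|g\|\leq e^{-q}\|g\|,
\]
because $2Le^{2L}\leq e^{4L}\leq(\pi/e)^{q}$.
\end{proof}

\subsection{A triangular system}

\begin{proviso}\label{proviso:v}
For the rest of this section, we fix $\sigma\in(0,1)$, an integer $n_0\geq e^{12}$ and a real analytic function $v$ on $[n_0,+\infty)$, definable in $\R_{\an,\exp}$, such that
\[
2<v(x)\leq\frac{x}{(\log x)^3}\qquad\text{and}\qquad xv'(x)\geq\sigma v(x).
\]
We put $v_n=v(n)$ and $p(x)=(1/v(x),e^{-v(x)})\in\mathbb D$.
\end{proviso}

The two examples we use are $v=x/(\log x)^3$, with $\sigma=1/2$, and $v=x^\sigma$, with $n_0$ large. For $n_0\leq j\leq k$, consider the Blaschke product
\[
B_{k,j}(\zeta)=\prod_{n_0\leq n\leq k,\ n\neq j}\frac{\zeta-v_n}{\zeta+v_n},
\]
an element of $\mathcal B$ of norm $1$. Put $\beta_k=B_{k,k}(v_k)>0$.

\begin{lem}\label{lem:blaschke}
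We have $|B_{k,j}(v_j)|\geq(\sigma/4e)^k$ and $\beta_k\geq(\sigma/4)^k$. If $v=x/(\log x)^3$, then $\beta_k\geq4^{-k}\exp(-O(k/\log k))$.
\end{lem}

\begin{proof}
For $n_0\leq n<j$ we have $v_j/v_n\geq(j/n)^\sigma$. By concavity of $\tanh$ on $[0,+\infty)$,
\begin{equation}\label{eq:tanh}
\frac{v_j-v_n}{v_j+v_n}\geq\tanh\left(\frac\sigma2\log\frac jn\right)\geq\sigma\,\frac{j-n}{j+n}.
\end{equation}
Therefore
\[
|B_{k,j}(v_j)|\geq\left(\frac\sigma{2k}\right)^{k-1}(j-1)!\,(k-j)!\geq\left(\frac\sigma{4k}\right)^{k-1}(k-1)!\geq\left(\frac{\sigma}{4e}\right)^k .
\]
The second bound follows from \eqref{eq:tanh} and
\[
\prod_{n=1}^{k-1}\frac{k-n}{k+n}=2\binom{2k}{k}^{-1}\geq4^{-k}.
\]
If $v=x/(\log x)^3$, then $xv'/v=1-3/\log x$. So for $j=k$ and $n\geq\sqrt k$, inequality \eqref{eq:tanh} holds with $1-6/\log k$ in place of $\sigma$. Using $\sigma=1/2$ for the other $n$, we get $\beta_k\geq2^{-\sqrt k}(1-6/\log k)^k4^{-k}$.
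\end{proof}

\begin{prop}\label{prop:triangular}
There are holomorphic functions $F_k$ on $\mathbb D$, for $k\geq n_0$, with real Taylor coefficients, such that $|F_k|\leq1$ and
\[
F_k(p(n))=0\quad(n_0\leq n<k),\qquad F_k(p(k))\geq\beta_k\exp(-O(k/\log k)).
\]
\end{prop}

\begin{proof}
Fix $k$. Let $V$ be the space of complex vectors indexed by $n_0\leq n\leq k$, with the maximum norm. Define $\ev:\mathcal B\to V$ by $\ev(g)=(g(v_n))_n$. The map
\[
J:V\to\mathcal B,\qquad J(c)=\sum_jc_j\,\frac{B_{k,j}}{B_{k,j}(v_j)},
\]
is a right inverse of $\ev$. By Lemma \ref{lem:blaschke}, $\|J\|\leq e^{C_1k}$ for some integer $C_1\geq1$ depending only on $\sigma$.

Let $L=\lceil k/(\log k)^2\rceil$ and $q=(C_1+1)k$. Then $q\geq30L$, and $2<v_n\leq L$ for $n_0\leq n\leq k$. By the Sampling Lemma \ref{lem:sampling}, the linear map
\[
T:\mathcal B\to V,\qquad T(g)=\left(v_n^{2L}(1+v_n/L)^qF_g(p(n))\right)_n,
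\]
satisfies $\|T-\ev\|\leq e^{-q}$. Hence $\|TJ-\mathrm{id}\|\leq e^{-k}$, so $TJ$ has an inverse of norm at most $2$. Put
\[
g=B_{k,k}-J(TJ)^{-1}(T-\ev)B_{k,k}.
\]
Then $\|g\|\leq2$ and $T(g)=\ev(B_{k,k})=(0,\ldots,0,\beta_k)$. Let
\[
F_k(t,u)=\frac{F_g(t,u)+\overline{F_g(\bar t,\bar u)}}{4L4^L}.
\]
This function has real coefficients, is bounded by $1$, and vanishes at $p(n)$ for $n_0\leq n<k$. Finally,
\[
\log\frac{\beta_k}{F_k(p(k))}\leq\log(2L4^L)+2L\log v_k+\frac{qv_k}L=O\left(\frac k{\log k}\right).\qedhere
\]
\end{proof}

\subsection{Interpolation}

\begin{thm}[Interpolation]\label{thm:interpolation}
There is a constant $C_0$, depending only on the data in Proviso \ref{proviso:v}, such that the following holds with $\lambda_k=\beta_k\exp(-C_0k/\log k)$.

Let $h,\Lambda\in\cH$ with $\Lambda>0$, and let $(A_k)$ be a sequence of subsets of $\R$. Suppose that, for all large $k$, every interval $[y,y+\lambda_k\Lambda(k)]$ with $|y-h(k)|\leq\Lambda(k)$ contains at least two points of $A_k$. Then there are $2^{\aleph_0}$ germs $f\in\cH$ of the form
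\[
f=h+\Lambda\cdot F(1/v,e^{-v}),
\]
with $F$ holomorphic on $\mathbb D$, real at real points and bounded by $1$, such that $f(k)\in A_k$ for all large $k$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:triangular}, we can choose $C_0$ so that $k^{-2}F_k(p(k))\geq\lambda_k$ for all $k\geq n_0$. Let $k_0\geq n_0$ be such that the hypothesis holds for $k\geq k_0$. We choose $c_k\in[0,k^{-2}]$ recursively, for $k\geq k_0$, so that
\[
h(k)+\Lambda(k)\sum_{k_0\leq j\leq k}c_jF_j(p(k))\in A_k .
\]
Since $\sum_{j\geq k_0}j^{-2}<1$, the hypothesis gives at least two choices at each step.

The series $F=\sum_kc_kF_k$ converges uniformly on $\mathbb D$, and $|F|\leq1$. The restriction of $F$ to $[-1/4,1/4]^2$ is definable in $\R_{\an}$, so $f=h+\Lambda\cdot(F\circ p)$ lies in $\cH$. As $F_j(p(k))=0$ for $j>k$, we have $f(k)\in A_k$ for all $k\geq k_0$. Distinct sequences $(c_k)$ give functions $F\circ p$ which differ at some integer. These functions are analytic on $[n_0,+\infty)$, so their germs at $+\infty$ are distinct.
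\end{proof}

\section{The Main Theorem}\label{sec:main}

\subsection{Integer-valued germs}

Recall that $\cH$ is the Hardy field of $\R_{\cA,\exp}$, where $\cA$ is $\an$, $\an^*$ or any other class as in Proviso \ref{proviso:A}. The following result is proved in Subsection \ref{subsec:proof}.

\begin{mainthm}
\
\begin{enumerate}
\item Every integer-valued $f\in\cH$ with $\rho(f)<4$ is an exponential polynomial whose bases have the form $4\cos^2(\pi r)$, with $r\in\mathbb Q$.
\item There is an absolute constant $C>0$ such that, for every $h\in\cH$ and every real sequence $(\theta_n)$, there are $2^{\aleph_0}$ germs $f\in\cH$ with
\[
|f-h|\leq4^x\exp(Cx/\log x)\qquad\text{and}\qquad f(n)\in\theta_n+\Z\ \text{ for all large }n.
\]
\item An integer-valued $f\in\cH$ of finite rate is an exponential polynomial if and only if it is sparse. In this case its bases are algebraic integers.
\end{enumerate}
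\end{mainthm}

By the \emph{generating series} of a germ $f$ we mean $\sum_nf(n)w^{-n}$, summed over all large $n$. The choice of the first index does not affect its singularities in $\CC\setminus\{0\}$. We use four classical facts.

\begin{thm}\label{thm:classical}
Let $\Phi(w)=\sum_{n\geq0}a_nw^{-n}$, with $a_n\in\Z$, converge near $\infty$.
\begin{enumerate}
\item \textup{(P\'olya \cite{Pol28})} If $\Phi$ extends holomorphically to the complement of a compact set of logarithmic capacity less than $1$, and this complement is connected, then $\Phi$ is rational.
\item \textup{(Fatou, see \cite[Chapter I]{Sal63})} If $\Phi$ is rational, then its nonzero poles are exactly the roots of some monic polynomial in $\Z[w]$.
\item \textup{(Cantor \cite{Can65})} If $\sum_nQ(n)a_nw^{-n}$ is rational for some nonzero polynomial $Q$, then $\Phi$ is rational.
\item \textup{(Wigert, see \cite[\S1]{Bie55})} If $G$ is entire and $|G(z)|\leq e^{o(|z|)}$, then $\sum_{n\geq0}G(n)w^{-n}$ extends holomorphically to $\CC\setminus\{1\}$.
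\end{enumerate}
\end{thm}

\begin{lem}\label{lem:rational}
Let $f\in\cH$ be integer-valued, and suppose that its generating series is rational, with all its poles in $[0,+\infty)$. Then $f$ is an exponential polynomial whose bases are the nonzero poles. These are algebraic integers, and every conjugate of a base is a base.
\end{lem}

\begin{proof}
By partial fractions, $f$ agrees at all large integers with an exponential polynomial whose bases are the nonzero poles. Both germs lie in the Hardy field $\cH$, so they are equal. The last assertion is Theorem \ref{thm:classical}(2).
\end{proof}

In particular, the lemma applies to every integer-valued exponential polynomial.

\subsection{Linear recurrences}

The next lemma is a minimum modulus estimate of Cartan type. It says that a function which is controlled on a wide enough sector, and is not too small, has almost constant size on the exponential scale.

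\begin{lem}\label{lem:minimum}
Given $\delta,K>0$, there is $\Theta>14$ with the following property. Let $X$ be a positive integer, and let $E$ be holomorphic with $|E|\leq e^X$ on the region $|\log(z/X)|\leq\Theta$ of the Riemann surface of the logarithm. Suppose that
\[
M:=\max_{|\log(z/X)|\leq2}|E(z)|\geq e^{-KX}.
\]
Then $|E(n)|\geq Me^{-\delta X}$ for all but at most $\delta X$ integers $n\in[X,2X]$.
\end{lem}

\begin{proof}
Put $G(\xi)=E(Xe^\xi)$ and $\eta=(K+1)\log7/\log(\Theta/2)$. By the three circles theorem, $|G|\leq Me^{\eta X}$ for $|\xi|\leq14$. Choose $\xi_0$ with $|\xi_0|=2$ and $|G(\xi_0)|=M$, and let $D$ be the open disc of centre $\xi_0$ and radius $6$. By Jensen's formula on the concentric disc of radius $12$, the number $\nu$ of zeros of $G$ in $D$ is at most $2\eta X$.

Write $G=BG_1$, where $B$ is the Blaschke product for $D$ formed with these zeros. The function $\log(Me^{\eta X}/|G_1|)$ is harmonic and nonnegative on $D$, and is at most $\eta X$ at $\xi_0$. By Harnack's inequality, $|G_1|\geq Me^{-2\eta X}$ for $|\xi-\xi_0|\leq3$. This smaller disc contains the points $\xi_n=\log(n/X)$, $X\leq n\leq2X$, which are at mutual distance at least $1/(2X)$.

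On the smaller disc, the factor $b_a$ of $B$ belonging to a zero $a$ satisfies $|\xi-a|/9\leq|b_a(\xi)|\leq1$. For each zero $a$, discard the at most two integers $n$ with $|\xi_n-\re a|<1/(2X)$. Summing over the remaining $n$, we get
\[
\sum_n\log\frac1{|b_a(\xi_n)|}\leq2\sum_{j=1}^{X+1}\log\frac{18X}{j}\leq16X .
\]
So $|B(\xi_n)|<e^{-\delta X/2}$ for at most $32\nu/\delta$ of the remaining $n$. Thus, with at most $(4+64/\delta)\eta X$ exceptions, we have $|E(n)|\geq Me^{-(2\eta+\delta/2)X}$. It suffices to take $\Theta$ so large that $(4+64/\delta)\eta\leq\delta$.
\end{proof}

\begin{prop}[Recurrence]\label{prop:recurrence}
Let $f\in\cH$ be nonzero, integer-valued and sparse. There are $P_0,\ldots,P_{s-1}\in\Z[x]$, not all zero, such that
\[
\sum_{a<s}P_a(x)f(x+a)=0\quad\text{in }\cH .
\]
\end{prop}

\begin{proof}
Since $|f(n)|\geq1$ for large $n$, we have $\rho(f)\geq1$. Let $\alpha_i,g_i,r_i$ be as in Proposition \ref{prop:decomposition}. We fix constants in the following order. Put $A=2\alpha_1$ and $K=3\log A+2$. Choose $I$ with $\rho(r_I)<e^{-K-1}$. Choose $\delta>0$ such that
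\begin{equation}\label{eq:delta}
I\delta+\sum_{i<j\leq I}\frac{4\delta}{\log(\alpha_i/\alpha_j)}<\frac12 .
\end{equation}
Let $\Theta$ be given by Lemma \ref{lem:minimum} for $\delta$ and $K'=K+4\log A$. Finally, let $N$ be an integer which is large with respect to $f$ and all these data, and put $s=\lceil N^{2/3}\rceil$.

\emph{Construction.} We look for $P_a\in\Z[x]$ of degree less than $s$ such that
\[
E(x):=\sum_{a<s}P_a(x)f(x+a)
\]
vanishes at all integers of $[N,2N]$. This is a homogeneous system of $N+1$ linear equations in $s^2\geq N^{4/3}$ unknowns, whose coefficients are integers bounded by some $H=e^{O(N)}$. By Siegel's lemma \cite[Lemma D.4.1]{HS00}, it has a nonzero integer solution bounded by
\[
(s^2H)^{(N+1)/(s^2-N-1)}=\exp(O(N^{2/3})).
\]
Fix such a solution. Note that $E(n)\in\Z$ for all $n\geq N$.

\emph{Extrapolation.} Suppose that $E$ vanishes at the integers of $[X,2X]$, for some integer $X\geq N$. We claim that it vanishes at the integers of $[2X,4X]$. By induction, $E$ then vanishes at all $n\geq N$, so $E=0$ in $\cH$, as required.

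Put
\begin{equation}\label{eq:Ei}
E_i(z)=\sum_{a<s}P_a(z)\alpha_i^ag_i(z+a).
\end{equation}
For $i\leq I$, this function is holomorphic on $|\log(z/X)|\leq\Theta$. On this region we have $\sum_a|P_a(z)|A^a\leq\exp(O(X^{2/3}\log X))$ and $|g_i(z+a)|\leq e^{o(X)}$, so $|E_i|\leq e^X$. Let $M_i$ be the maximum of $|E_i|$ on $|\log(z/X)|\leq2$, a region which contains $[X,4X]$. Let $\mathcal I$ be the set of $i\leq I$ with $M_i\geq e^{-K'X}$. We have
\[
E(x)=\sum_{i\leq I}\alpha_i^xE_i(x)+\sum_{a<s}P_a(x)r_I(x+a).
\]
On $[X,4X]$, the last sum is at most $e^{-KX}$ in modulus, and so is each term of the first sum with $i\notin\mathcal I$. Hence
\begin{equation}\label{eq:error}
\Big|E(x)-\sum_{i\in\mathcal I}\alpha_i^xE_i(x)\Big|\leq(I+1)e^{-KX}\qquad(X\leq x\leq4X).
\end{equation}
If $\mathcal I$ is empty, then $|E|<1$ on $[X,4X]$ and the claim follows. Suppose that it is not. For $i<j$ in $\mathcal I$, the inequality
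\[
\left|\log(\alpha_i^nM_i)-\log(\alpha_j^nM_j)\right|\leq2\delta X
\]
holds for at most $4\delta X/\log(\alpha_i/\alpha_j)+1$ integers $n$. By \eqref{eq:delta} and Lemma \ref{lem:minimum}, there is an integer $n\in[X,2X]$ for which all these inequalities fail and $|E_i(n)|\geq M_ie^{-\delta X}$ for all $i\in\mathcal I$. At this point one term dominates. With $\mu=\max_{i\in\mathcal I}\alpha_i^nM_i$, we deduce from $E(n)=0$ and \eqref{eq:error} that
\[
\mu\left(e^{-\delta X}-Ie^{-2\delta X}\right)\leq(I+1)e^{-KX}.
\]
As $\delta<1/2$, this gives $\mu\leq e^{(1-K)X}$. For $x\in[2X,4X]$ and $i\in\mathcal I$, we therefore have
\[
|\alpha_i^xE_i(x)|\leq\alpha_i^{x-n}\mu\leq A^{3X}e^{(1-K)X}=e^{-X}.
\]
By \eqref{eq:error}, $|E|<1$ on $[2X,4X]$. Since $E$ takes integer values at integers, the claim is proved.
\end{proof}

\subsection{Proof of the Main Theorem}\label{subsec:proof}

\begin{proof}[Proof of \textup{(1)}]
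We may assume that $f\neq0$, so that $1\leq\rho:=\rho(f)<4$. Let $g$ be given by Proposition \ref{prop:continuation}. The generating series of $f-g$ converges for all $w\neq0$, and that of $g$ converges for $|w|>\rho$. We continue the latter by Lindel\"of's method \cite{Lin05}.

Fix $\Theta<\pi/2$. For a large integer $n_1$, the estimate of Proposition \ref{prop:continuation} holds on the region $|\arg(z-n_1+\frac12)|\leq\Theta$. Let $\gamma$ be its positively oriented boundary. For $w\notin[0,+\infty)$, write $-w=|w|e^{i\tau}$ with $|\tau|<\pi$. At the points of the region which stay at a fixed positive distance from $\Z$, we have
\[
\left|\frac{g(z)(-w)^{-z}}{\sin\pi z}\right|\leq\exp\Big(\re z\,\log\frac\rho{|w|}-(\pi-|\tau|)\,|\im z|+o(|z|)\Big).
\]
For $|w|>\rho$, the residue theorem therefore gives
\[
\sum_{n\geq n_1}g(n)w^{-n}=\frac1{2i}\int_\gamma\frac{g(z)(-w)^{-z}}{\sin\pi z}\,dz .
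\]
The integral converges locally uniformly on the connected open set defined by $\log(\rho/|w|)<(\pi-|\tau|)\tan\Theta$. As $\Theta\to\pi/2$, these sets exhaust $\CC\setminus[0,+\infty)$.

Hence the generating series of $f$ extends holomorphically to $\CC\setminus[0,\rho]$. The segment $[0,\rho]$ has capacity $\rho/4<1$, so the series is rational by Theorem \ref{thm:classical}(1). By Lemma \ref{lem:rational}, $f$ is an exponential polynomial, and each base $\alpha$ is an algebraic integer with all its conjugates in $(0,4)$. By Kronecker's theorem \cite{Kro57}, an algebraic integer with all its conjugates in $[-2,2]$ has the form $2\cos(2\pi r)$ with $r\in\mathbb Q$. Applying this to $\alpha-2$, we get $\alpha=4\cos^2(\pi r)$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
Take $v=x/(\log x)^3$, $\sigma=1/2$ and $n_0=\lceil e^{12}\rceil$ in the Interpolation Theorem \ref{thm:interpolation}. By Lemma \ref{lem:blaschke}, there is an absolute constant $C>0$ such that $\Lambda=4^x\exp(Cx/\log x)$ satisfies $\lambda_k\Lambda(k)\geq2$ for all large $k$. Apply the theorem with $A_k=\theta_k+\Z$.
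\end{proof}

\begin{proof}[Proof of \textup{(3)}]
Exponential polynomials are sparse, by Example \ref{ex:sparse}. Conversely, let $f$ be nonzero, integer-valued and sparse. Let $\alpha_i,g_i,r_i$ be as in Proposition \ref{prop:decomposition}, let the $P_a$ be as in Proposition \ref{prop:recurrence}, and define $E_i\in\cZ$ by \eqref{eq:Ei} for every index $i$.

We first show that all the $E_i$ vanish. If $E_j=0$ for $j<i$, the recurrence gives $\alpha_i^xE_i(x)=-\sum_aP_a(x)r_i(x+a)$. So $\rho(E_i)\leq\alpha_{i+1}/\alpha_i<1$, and $E_i=0$ by Lemma \ref{lem:zerotype}. Thus
\begin{equation}\label{eq:gi}
\sum_{a<s}P_a(z)\alpha_i^ag_i(z+a)=0\qquad\text{for every }i.
\end{equation}

Next, there are only finitely many indices. Indeed, $g_i$ lies in a Hardy field and has rate $1$, so $g_i'/g_i\to0$ and $g_i(x+a)/g_i(x)\to1$. Let $d=\max_a\deg P_a$, and let $c_a$ be the coefficient of $x^d$ in $P_a$. Dividing \eqref{eq:gi} by $x^dg_i(x)$ and letting $x\to+\infty$, we see that $\alpha_i$ is a root of the nonzero polynomial $\sum_ac_aw^a$. So there is a last index $I$, and $\rho(r_I)=0$.

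Let $a_0$ be minimal with $P_{a_0}\neq0$. Equation \eqref{eq:gi} expresses $g_i(z+a_0)$ in terms of values of $g_i$ further to the right. Hence $g_i$ extends from a right half-plane to a meromorphic function $G_i$ on $\CC$, which still satisfies \eqref{eq:gi}. By the identity theorem, $G_i$ agrees with the holomorphic continuation of $g_i$ to a sector $S(2\pi,R)$. It follows that $G_i$ has finitely many poles and that $|G_i(z)|\leq e^{o(|z|)}$ as $|z|\to\infty$. If $\xi$ is the rightmost pole of $G_i$ in its class modulo $\Z$, then \eqref{eq:gi} at $z=\xi-a_0$ forces $P_{a_0}(\xi-a_0)=0$. So all the poles are algebraic, and there is a nonzero $Q\in\Z[x]$ such that $QG_1,\ldots,QG_I$ are entire.

For large $n$ we now have
\[
Q(n)f(n)=\sum_{i\leq I}\alpha_i^n\,(QG_i)(n)+Q(n)r_I(n)\in\Z .
\]
By Theorem \ref{thm:classical}(4), the generating series of $Qf$ is holomorphic outside the finite set $\{0,\alpha_1,\ldots,\alpha_I\}$, which has capacity $0$. By Theorem \ref{thm:classical}(1) it is rational, and by Theorem \ref{thm:classical}(3) so is the generating series of $f$. The former is obtained from the latter by applying $Q(-w\,d/dw)$, an operator which removes no nonzero pole. So the nonzero poles of the generating series of $f$ are among the $\alpha_i$, and Lemma \ref{lem:rational} concludes the proof.
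\end{proof}

\section{Applications to definability of integer sequences}\label{sec:applications}

We begin with the possible rates, and with the counterexamples to Wilkie's conjecture.

\begin{cor}\label{cor:rates}
The set of finite rates of nonzero integer-valued germs in $\cH$ is
\[
\left\{4\cos^2(\pi/m):\ m=3,4,5,\ldots\right\}\cup[4,+\infty).
\]
Every $\rho\in[4,+\infty)$ is the rate of $2^{\aleph_0}$ integer-valued germs, definable in $\R_{\an,\exp}$, which are not exponential polynomials.
\end{cor}

\begin{proof}
For $m\geq3$, the numbers $4\cos^2(\pi j/m)$, with $1\leq j<m/2$ and $j$ prime to $m$, form a full set of conjugate algebraic integers. The largest is $4\cos^2(\pi/m)$, and the sum of their $x$-th powers is integer-valued. By part (1) of the Main Theorem and Lemma \ref{lem:rational}, no other rates below $4$ occur.

For $\rho\geq4$, apply part (2) with $\cA=\an$, $\theta_n=0$ and $h=\rho^x\exp(2Cx/\log x)$. The resulting germs are asymptotic to $h$, whereas a nonzero exponential polynomial is asymptotic to some $cx^d\alpha^x$ with $d\in\mathbb N$.
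\end{proof}

The first rates are $1$, $2$, $(3+\sqrt5)/2$ and $3$. Thus the conclusion $f=P_1(x)+P_2(x)2^x$ of \cite{BMRW24} holds for all rates less than $(3+\sqrt5)/2$, and this bound is optimal.

\begin{cor}
\
\begin{enumerate}
\item Let $(a_n)$ be a sequence of integers with $\limsup|a_n|^{1/n}<4$ which does not eventually satisfy a linear recurrence with constant coefficients. Then no function definable in $\R_{\an^*,\exp}$ takes the value $a_n$ at every large $n$.
\item There is a germ $f\sim19^x$, definable in $\R_{\an,\exp}$, such that $f(n)$ is a prime number for every large $n$.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement follows from part (1) of the Main Theorem. For the second, apply the Interpolation Theorem \ref{thm:interpolation} with $v=x/(\log x)^3$, $h=19^x$, $\Lambda=18.9^x$, and each $A_k$ equal to the set of primes. By Lemma \ref{lem:blaschke}, $\lambda_k\Lambda(k)\geq4.72^k$ for large $k$. By \cite{BHP01}, the interval $[y-y^{0.525},y]$ contains a prime for all large $y$. Since $19^{0.525}<4.7$, the hypothesis of the theorem holds.
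\end{proof}

The first statement applies, for example, to the partition numbers, whose growth is subexponential and faster than any polynomial. Our last example shows that the group $\cN$ in Definition \ref{def:sparse} cannot be replaced by $\{\m:\log\m=O(x^\sigma)\}$ for any $\sigma>0$.

\begin{example}
Let $\sigma\in(0,1)$ be rational, and choose $4/\sigma<\lambda<\rho$ with $\rho$ transcendental. By Lemma \ref{lem:blaschke} and the Interpolation Theorem \ref{thm:interpolation}, applied with $v=x^\sigma$, there is a convergent power series $F$ such that
\[
f=\rho^x+\lambda^xF\left(x^{-\sigma},e^{-x^\sigma}\right)
\]
is integer-valued. Its support meets at most two cosets of the larger group. But its rate is transcendental, so by Lemma \ref{lem:rational} it is not an exponential polynomial.
\end{example}

\end{document}
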